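# Inverting the Hopf map over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Andrews and Miller computed the η-periodic motivic stable stems over ℂ. Bachmann and Hopkins explained the answer by a two-term resolution of the η-periodic sphere, known over bases on which 2 is invertible. We construct such a resolution over ℤ, hence over every scheme. We compute all η-periodic stable stems of every Dedekind domain, with no condition on residue characteristics. We also enlarge the range in which inverting η is known to be an isomorphism, and so determine the motivic stable stems of ℤ in a half-plane.

## 1. Introduction

Write π_{m+(n)} for maps out of S^m ∧ 𝔾_m^{∧n}. The Hopf maps η, ν, σ of the motivic sphere **1** have degrees 0+(1), 1+(2), 3+(4). For η-periodic spectra the weight n is irrelevant, and we write π_m. We write E(R) for the spectrum of sections of E over a ring R, and **π**_m for Nisnevich homotopy sheaves. Put

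𝕊 = **1**[η⁻¹]_(2).

Let KW = KQ[η⁻¹] be the Witt theory spectrum of [CHN]. Let kw be its connective cover over ℤ, pulled back to other bases, and let β ∈ π₄kw(ℤ) be the periodicity class.

### Previously known results

* Andrews and Miller [AM] computed π_*𝕊(ℂ) by inverting α₁ in the 2-primary Adams–Novikov E₂-term Ext^{s,t}. They showed that this localization is onto for t−s < 5s−4 and bijective for t−s < 5s−10.
* After [GI, Wi, OR], Bachmann and Hopkins [BH20] constructed a fibre sequence 𝕊 → kw_(2) → Σ⁴kw_(2) over all fields of characteristic ≠ 2. Bachmann [Ba22] extended it to ℤ[1/2].
* Bachmann and Hopkins [BH26] recently computed the p-complete stable stems of fields of characteristic p. With [AM], this gives π_*𝕊(k) for fields k of characteristic 2.
* Over ℤ, Röndigs [Rö] computed π_{m+(n)}**1** for m ≤ 0. He also proved cellularity of kw over Dedekind domains, and absolute purity of **1**[η⁻¹] over mixed characteristic discrete valuation rings.
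* Over fields of characteristic ≠ 2, with the exponential characteristic inverted and under the hypotheses of [ORØ, Theorem 5.5] or [OR, Corollary 4.9], inverting η was known to be an isomorphism in the region bounded by 2n = max(3m+5, 4m).

To my knowledge, neither the resolution over ℤ nor the positive η-periodic stems of ℤ were known.

### New results

**Theorem A.** Over Spec ℤ, and hence over every scheme, there is a fibre sequence

$$\mathbb S\longrightarrow \mathrm{kw}_{(2)}\xrightarrow{\ \varphi\ }\Sigma^4\mathrm{kw}_{(2)}$$

whose first map is the unit. For n ≥ 1 we have φ(βⁿ) = e_n βⁿ⁻¹ with e_n ∈ 8n·ℤ_(2)^×.

For an abelian group G, let G[d] and G/d be the kernel and cokernel of multiplication by d.

**Theorem B.** Let R be a field, a Dedekind domain, or a henselian local ring of a smooth scheme over one of these. Let L_r be the 2-localized symmetric L-groups of R. Then π_m𝕊(R) = 0 for m < −1, and π_m𝕊(R) = L_m for m = −1, 0, 1. For n ≥ 1,

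$$\begin{aligned}
\pi_{4n-2}\mathbb S(R)&\cong L_2\oplus L_{-1}/8n, &\qquad \pi_{4n-1}\mathbb S(R)&\cong L_{-1}[8n]\oplus L_0/8n,\\
\pi_{4n}\mathbb S(R)&\cong L_0[8n]\oplus L_1, & \pi_{4n+1}\mathbb S(R)&\cong L_1\oplus L_2 .
\end{aligned}$$

The L-groups of a Dedekind domain are described by Witt groups of fields in (Q5) below. Away from 2, the η-periodic stems are the stable cohomotopy of the real spectrum of R [Ba18].

**Theorem C.** Let D be ℤ or any field. The map

π_{m+(n)}**1**(D) → π_m **1**[η⁻¹] (D)

is onto for 2n > 3m and bijective for 2n > 3m+3. For an arbitrary Dedekind domain it is onto for 2n > 3m+1 and bijective for 2n > 3m+4. Likewise, Ext^{s,t} → α₁⁻¹Ext^{s,t} is onto for t−s < 5s and bijective for t−s < 5s−6.

No prime is inverted in the motivic statements. The constant in "2n > 3m+3" cannot be lowered over ℤ or ℂ: the class ν³ ∈ π_{3+(6)} is nonzero by Betti realization, and ην = 0 [DI].

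**Corollary D.** Let π_m^s be the classical stable stems. Then π₀ **1**[η⁻¹] (ℤ) = ℤ, and for m > 0

$$\pi_m\mathbf 1[\eta^{-1}](\mathbb Z)\cong \pi^s_m[\tfrac12]\oplus\begin{cases}\mathbb Z/2& m\equiv 0,1 \pmod 4,\\ 0& m\equiv 2\pmod 4,\\ \mathbb Z_{(2)}/8k& m=4k-1.\end{cases}$$

These are also the unlocalized groups π_{m+(n)}**1**(ℤ) whenever 2n > 3m+3.

The list begins ℤ, ℤ/2, 0, ℤ/24, ℤ/2, ℤ/2, 0, ℤ/240. The case m = 0 is due to Röndigs.

### Method

We do not extend the Adams operation used in [BH20]. Instead we characterize kw_(2) over ℤ by three properties, and show that the fourfold desuspension of the cofibre of the unit has the same properties. The algebraic theorem of Andrews and Miller, through [BH26], bounds the size of the sphere over 𝔽₂. Over ℤ[1/2], our φ agrees with Bachmann's up to an automorphism of the target.

## 2. Quoted results

Several of these inputs, notably [BH26], are recent preprints. Put U = Spec ℤ[1/2].

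**(Q1)** [AM]. We have α₁⁻¹Ext = 𝔽₂[α₁^{±1}, α₃, α₄]/(α₄²), with α_j ∈ Ext^{1,2j}. Also π_*𝕊(ℂ) = 𝔽₂[σ, μ]/(σ²), with |σ| = 3 and |μ| = 4. The Hopf map σ is defined over ℤ [DI].

**(Q2)** [Ba22]. Over U we have **π**_*kw = **W**[β], where **W** is the Witt sheaf. The cofibre of the unit 𝕊 → kw_(2) over U is Σ⁴kw_(2). By [BH20, Theorem 8.1], π_{4n−1}𝕊(ℝ) = ℤ_(2)/8n for n ≥ 1.

**(Q3)** [BH26, §1.2].

(a) For a field k of characteristic 2, the bigraded homotopy of **1**^∧₂ over k is Ext ⊗_{ℤ[η]} K^{MW}_*(k)^∧₂. Here Ext^{s,2n} lies in degree (n−s)+(n), and η acts on Ext as α₁. We use this only as an isomorphism of K^{MW}_*(k)-modules.

(b) The Hopkins–Morel equivalence MGL/(a₁, a₂, …) ≃ Hℤ holds over every scheme.

**(Q4)** [CHN]; see also [KRØ, §2]. KQ is a (4+(4))-periodic E_∞-ring, compatible with base change, and KQ/η = KGL. On regular Noetherian schemes of finite dimension, KW represents symmetric L-theory. Absolute purity holds for KQ. Thus for a closed point i: Spec κ → Spec D of a Dedekind domain, a uniformizer gives an equivalence of KW-modules Σi^!KW ≃ KW_κ.

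Over a field k, π_{0+(0)}KQ = GW(k) and π_{3+(3)}KQ = 0 [KRØ, §4]. Over 𝔽₂, **π**_*KW = **W**[a^{±1}] with |a| = 2, and the unit is an isomorphism on **π**₀ of the η-periodic sphere [Rö, Propositions 4.6, 4.7].

**(Q5)** [CDH, III]. Symmetric L-theory is 4-periodic. For a field k, the odd groups vanish and L₀(k) = W(k). The group L₂(k) is W(k) in characteristic 2, and is 0 otherwise. For a Dedekind domain D with fraction field K, and r = 0, 2, there is an exact sequence

$$0\to L_r(D)\to L_r(K)\to\bigoplus_{\mathfrak p}L_r(\kappa(\mathfrak p))\to L_{r-1}(D)\to0 .$$

For r = 0 the middle map is the second residue. In particular, L₋₁ of a discrete valuation ring vanishes, and L₀, L₁, L₂, L₃ of ℤ are ℤ, ℤ/2, 0, 0.

**(Q6)** Genuine symmetric L-theory of commutative rings sits in a cofibre sequence K_{hC₂} → GW^{gs} → L^{gs}, with K connective [CDH, II]. The spectrum τ_{≥0}GW^{gs} is the group completion of the groupoid of unimodular symmetric forms [HS]. This group completion and K are left Kan extended from smooth ℤ-algebras, by an argument of Bhatt and Lurie [EHKSY, Appendix A]. For smooth algebras over a field or Dedekind domain, GW^{gs} → GW^s is an isomorphism in degrees ≥ −1 [Sch].

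We also use localization and continuity for SH, and Morel's theorem that **π**₀**1**[η⁻¹] = **W** over a field. A map in SH(𝔽₂) is an equivalence if it is an isomorphism on homotopy groups over all finitely generated fields of characteristic 2.

"Connective" refers to the t-structure generated by the Σ^∞X₊ ∧ 𝔾_m^{∧n}, with X smooth and n ∈ ℤ. Over a field it is detected by homotopy sheaves [Ho, §2]. Over a Dedekind domain we use three facts.

* **(t1)** E lies in SH_{<0} if and only if its homotopy sheaves vanish in degrees m ≥ 0.
* **(t2)** If the homotopy sheaves of E vanish in degrees m < 0, then E is connective.
* **(t3)** If E is connective, then π_{m+(n)}E(D) = 0 for m < −1 [SS, Dr].

Fact (t1) follows from the definition. Fact (t2) follows from the standard presentation

$$E\simeq\operatorname{colim}_n\ \mathbb G_m^{\wedge -n}\wedge\sigma^\infty\omega^\infty(\mathbb G_m^{\wedge n}\wedge E),\tag{1}$$

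where ω^∞ is the underlying Nisnevich sheaf of spectra and σ^∞ is its left adjoint.

## 3. Connective Witt theory over Dedekind domains

This section is preparatory. Related statements appear in [HJNY, KRØ, Rö]; we prove the forms we need. The first lemma is the usual Gersten injectivity argument; compare [SS], [BEM, Lemma 5.56] and [BK, §3].

**Lemma 3.1.** Let O be a discrete valuation ring with uniformizer ϖ. Let R be the henselian local ring of a smooth O-scheme X at a point x of the special fibre. For E ∈ SH(O), the map π_*E(R) → π_*E(R_(ϖ)) is injective.

*Proof.* We may assume O is henselian. After shrinking X in the Nisnevich topology, a class in the kernel comes from a class supported on Z = V(f), with f ∉ ϖR.

After passing to a (pro-)Nisnevich neighbourhood of x, there is a (pro-)étale map X → 𝔸¹_V, with V essentially smooth, having the following property. It maps Z isomorphically onto a closed subscheme that is finite over V and whose preimage is Z.

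If the residue field of O is infinite, this is the presentation theorem of [SS, §2]. If it is finite, the residue field of R is separably generated over it. So R is a henselized polynomial ring O′{t₁, …, t_c}, where O′ is an essentially smooth henselian discrete valuation ring with uniformizer ϖ. We may assume that f is not a unit. After a substitution t_i ↦ t_i + t_c^{N_i} for i < c, we have f(0, …, 0, t_c) ≠ 0 mod ϖ. Henselian Weierstrass preparation now gives the property with V = Spec O′{t₁, …, t_{c−1}}.

By excision, our class comes from a class on ℙ¹_V supported on Z. That class vanishes on the section ∞. By 𝔸¹-invariance on ℙ¹∖0, it vanishes on the section 1. By 𝔸¹-invariance on ℙ¹∖∞, it vanishes on 𝔸¹_V, and hence on X. ∎

**Proposition 3.2.** Let D be a Dedekind domain or a field, and let k_D be the connective cover of KW_D.

(a) The sheaves **π**_m k_D vanish for m < 0 and agree with **π**_m KW_D for m ≥ 0. Moreover **π**₋₁KW_D = 0.

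(b) If D is not a field and i is a closed point, then Σi^!k_D → Σi^!KW_D ≃ KW_κ is a connective cover.

(c) The map from the pullback of k_ℤ to k_D is an equivalence. That is, k_D = kw_D.

(d) For R as in Theorem B, π_m kw(R) is L_m(R) if m ≥ −1, and is 0 if m < −1.

*Proof.* Over a field, (a) follows from (Q5) and the description of the t-structure. Otherwise let j be the inclusion of the generic point Spec K. By Lemma 3.1 and (Q5), every stalk of **π**₋₁KW_D vanishes. Localization and purity give a fibre sequence

$$\mathrm{KW}_D\to j_*\mathrm{KW}_K\xrightarrow{\ \delta\ }\bigoplus_{\mathfrak p} i_{\mathfrak p*}\mathrm{KW}_{\kappa(\mathfrak p)} ,$$

and so δ is onto on **π**₀.

By Lemma 3.1, the stalks of **π**_m j_*k_K at points of special fibres inject into values of π_m k_K on fields. Hence these sheaves vanish for m < 0. The cofibre of j_*k_K → j_*KW_K lies in SH_{<0}. By (t1) and (t2), j_*k_K is the connective cover of j_*KW_K, and its homotopy sheaves are obtained by truncation. The same holds for ⊕ i_{𝔭*}k_{κ(𝔭)}, since i_{𝔭*} is exact on Nisnevich sheaves.

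Thus δ induces a map j_*k_K → ⊕ i_{𝔭*}k_{κ(𝔭)}. Let F be its fibre. Since δ is onto on **π**₀, F has no negative homotopy sheaves. By the five lemma, F → KW_D is an isomorphism on **π**_m for m ≥ 0. So F = k_D by (t1) and (t2). This proves (a), and applying i^! to the sequence defining F proves (b).

For (c), let f: Spec D → Spec ℤ. By (1) and η-periodicity, it suffices to show that f^*ω^∞k_ℤ → ω^∞k_D is an equivalence of Nisnevich sheaves. By (a), ω^∞k_D is the sheafification of B ↦ τ_{≥0}L^s(B) on smooth D-algebras.

The maps GW^{gs} → GW^s and L^{gs} → L^s have the same fibre. So by (Q6) we may replace τ_{≥0}L^s with

τ_{≥0}L^{gs} = cofib(K_{hC₂} → τ_{≥0}GW^{gs}).

By (Q6), this functor is left Kan extended from smooth ℤ-algebras. This says exactly that the required map is an equivalence of presheaves on smooth affine D-schemes, before sheafification.

For (d), part (a) shows that the cofibre of k_D → KW_D has homotopy sheaves only in degrees ≤ −2. This gives the claim for m ≥ −1. The vanishing holds because Spec R has Nisnevich cohomological dimension at most 1. ∎

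## 4. The fibre at 2

In §§4–6, all η-periodic spectra and all Witt groups are localized at 2, except in the proof of Corollary D.

**Lemma 4.1.** There is a class α ∈ π₂𝕊(𝔽₂) whose image in π₂kw(𝔽₂) = 𝔽₂ is nonzero.

*Proof.* We work over 𝔽₂, where 2η = 0. Choose v₁ ∈ π_{1+(1)}(**1**/2) with boundary η. By (Q3a), π_{1+(1)}**1**^∧₂ = Ext^{0,2} = 0 and π_{0+(1)}**1**^∧₂ = ℤ/2. Hence 2v₁ = 0, and v₁ extends to a map v: Σ^{1+(1)}**1**/2 → **1**/2.

The image of v₁ in KGL/2 = (KQ/2)/η is nonzero. Otherwise its image in KQ/2 would be ηy, with y ∈ π_{1+(0)}(KQ/2). The boundary of y is 2-torsion in GW(𝔽₂) = ℤ, hence zero. Then η = 0 in KQ, contradicting KW ≠ 0.

Therefore v acts on ⊕_n π_{n+(n)}(KGL/2) = 𝔽₂[b^{±1}] as multiplication by the Bott class b. So v²v₁ has nonzero image in π_{3+(3)}(KGL/2), and hence in π_{3+(3)}(KQ/2).

Let α ∈ π_{2+(3)}**1** be the boundary of v²v₁. Since π_{3+(3)}KQ = 0, the image of α in π_{2+(3)}KQ is nonzero. For n ≥ 3, the kernel of η on π_{2+(n)}KQ is a quotient of π_{3+(n+1)}KGL = K_{2−n}(𝔽₂) = 0. So α is nonzero in KW. ∎

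Let Λ = **W**[α], a sheaf of graded polynomial rings over 𝔽₂. It acts naturally on the homotopy sheaves of every η-periodic spectrum over 𝔽₂. By Lemma 4.1 and (Q4),

$$\boldsymbol\pi_*\mathrm{kw}_{\mathbb F_2}\text{ is free over }\Lambda\text{ on }1.\tag{2}$$

From now on, let i: Spec 𝔽₂ → Spec ℤ and j: U → Spec ℤ be the inclusions. For E over ℤ put

ΨE = i^* j_* j^*E.

This depends only on j^*E. Localization gives a cofibre sequence

$$i^*E\xrightarrow{\ \mathrm{sp}\ }\Psi E\xrightarrow{\ \delta\ }\Sigma i^!E$$

and an equivalence

$$E(\mathbb Z)\simeq E(U)\times_{\Psi E(\mathbb F_2)}E(\mathbb F_2).\tag{3}$$

By (Q2),

π₀𝕊(U) = W(ℤ[1/2]) = ℤ_(2)[u]/(u²−1, 2u−2), where u = ⟨2⟩.

This ring is local, and its units are the elements of odd rank. The element u acts naturally on ΨE for every 𝕊-module E.

**Definition.** An 𝕊-module E over ℤ is *pure* if (sp, u·sp): i^*E ⊕ i^*E → ΨE is an equivalence. Equivalently, δ∘u∘sp: i^*E → Σi^!E is an equivalence.

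**Lemma 4.2.** kw is pure.

*Proof.* For E = KW, (Q4) shows that δ∘u∘sp is a map between free KW_{𝔽₂}-modules of rank one. It is multiplication by δ(u) ∈ W(𝔽₂) = 𝔽₂.

If δ(u) were zero, u would lift to W(ℤ) = ℤ_(2). Comparing signatures would give u = 1, which is false. So KW is pure.

By Proposition 3.2(b) and (c), the map δ∘u∘sp for kw is the connective cover of the one for KW. ∎

The purity assertion in the next proposition is a form of Röndigs's theorem [Rö]. We need it together with an explicit basis.

**Proposition 4.3.** The Λ-module **π**_*𝕊_{𝔽₂} is free on 1 and σ, and 𝕊 is pure.

*Proof.* Put Λ′ = Λ[u]/(u²−1). By (2) and Lemma 4.2, **π**_*Ψkw is free over Λ′ on 1.

By (Q2), over U there is a cofibre sequence Σ³kw → 𝕊 → kw. Call its first map ∂, and apply i^* j_*. The map **π**_*Ψ𝕊 → **π**_*Ψkw is Λ′-linear and hits 1, so it is onto. We obtain an exact sequence of Λ′-modules

$$0\to\Lambda'\cdot\partial(1)\to\boldsymbol\pi_*\Psi\mathbb S\to\Lambda'\cdot 1\to0,$$

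whose outer terms are free.

Since π₃kw(ℤ) = 0, we have j^*σ = ∂(w) for some w ∈ W(ℤ[1/2]). By (Q1), σ is nonzero over ℂ. So w has odd rank and is a unit. Therefore **π**_*Ψ𝕊 is free over Λ′ on sp(1) and sp(σ). In particular, the composite

$$\Lambda\{1,\sigma\}\longrightarrow\boldsymbol\pi_*\mathbb S_{\mathbb F_2}\xrightarrow{\ \mathrm{sp}\ }\boldsymbol\pi_*\Psi\mathbb S$$

is a split injection of Λ-modules. Hence so is the first map.

Let k be a finitely generated field of characteristic 2. The fibre of **1** → **1**^∧₂ is uniquely 2-divisible, and 2η = 0 over k. So this map becomes an equivalence after inverting η. By (Q3a) and (Q1), the W(k)-module π_m𝕊(k) is free of rank one for m = 0 and m ≥ 2, and is zero otherwise.

The same is true of Λ{1, σ} evaluated at k. A split injection between free modules of rank one is an isomorphism. This proves the first assertion. Purity follows from the basis of **π**_*Ψ𝕊 found above. ∎

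## 5. Proof of Theorem A

**Definition.** An 𝕊-module E over ℤ is a *form of* kw if:

1. E is pure;
2. j^*E ≃ kw_U;
3. **π**_* i^*E is free over Λ on one generator z ∈ π₀E(𝔽₂).

By (2) and Lemma 4.2, kw itself is a form.

**Lemma 5.1.** Let E be a form of kw. There is a map x: 𝕊 → E such that i^*x = z and such that j^*x is the unit, for a suitable equivalence j^*E ≃ kw_U. Moreover, Σ⁻⁴cofib(x) is again a form of kw.

*Proof.* Choose an equivalence j^*E ≃ kw_U. It identifies π₀ΨE(𝔽₂) with 𝔽₂[u]/(u²−1), and the unit in π₀E(U) maps to 1.

By conditions 1 and 3, the elements sp(z) and u·sp(z) form an 𝔽₂-basis of this ring. So sp(z) is 1 or u. After multiplying the chosen equivalence by u if necessary, sp(z) = 1. By (3), the unit over U and the class z then glue to a class x ∈ π₀E(ℤ).

We check the three conditions for Σ⁻⁴cofib(x). It is pure because 𝕊 and E are. Condition 2 is (Q2). By Proposition 4.3, i^*x induces a map Λ{1, σ} → Λz on homotopy sheaves. This map sends 1 to z, and it sends σ to 0 because Λ is concentrated in even degrees. So it is onto with kernel Λσ. Therefore **π**_* i^*cofib(x) is free over Λ on one generator of degree 4. ∎

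**Proposition 5.2.** Every form E of kw is equivalent to kw.

*Proof.* We first construct a cell structure on E. Set E₀ = E. Inductively, take x_n: 𝕊 → E_n from Lemma 5.1 and set E_{n+1} = Σ⁻⁴cofib(x_n). This gives a sequence

E → Σ⁴E₁ → Σ⁸E₂ → ⋯.

Its colimit is zero, because by conditions 2 and 3 the restrictions of the colimit to U and 𝔽₂ have no homotopy sheaves. Put P_n = fib(E → Σ^{4n+4}E_{n+1}). Then P₀ = 𝕊 and colim P_n = E. The octahedral axiom gives cofibre sequences

Σ^{4n−1}𝕊 → P_{n−1} → P_n.

The obstructions to extending the unit P₀ → kw over the P_n lie in the groups π_{4n−1}kw(ℤ) = L₃(ℤ) = 0. So there is a map θ: E → kw with θx₀ = 1.

Over 𝔽₂, θ sends a free Λ-generator to a free Λ-generator. Hence i^*θ is an equivalence.

Over U, θ is an endomorphism of kw_U that fixes the unit. It acts on **π**_*kw_U = **W**[β] linearly over **W** = **π**₀𝕊. Write θ(βⁿ) = w_nβⁿ with w_n ∈ W(ℤ[1/2]). It remains to show that each w_n has odd rank, and this can be checked over ℂ.

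For n ≥ 1, (Q2) gives an exact sequence

π_{4n}𝕊(ℂ) → 𝔽₂βⁿ → 𝔽₂βⁿ⁻¹ → π_{4n−1}𝕊(ℂ) → 0.

The group π_{4n−1}𝕊(ℂ) is nonzero by (Q1). So the middle map is zero, and βⁿ comes from the sphere over ℂ. Since θ fixes the unit, it fixes βⁿ over ℂ. Thus w_n has odd rank, and j^*θ is an equivalence.

The pair (i^*, j^*) is conservative, so θ is an equivalence. ∎

*Proof of Theorem A.* The last paragraph of the proof of Lemma 5.1 applies to the unit 𝕊 → kw. So Σ⁻⁴cofib(𝕊 → kw) is a form of kw, and by Proposition 5.2 it is equivalent to kw. This gives the fibre sequence over ℤ, and pullback gives it over every scheme.

Since π_{4n−4}kw(ℤ) = ℤ_(2)βⁿ⁻¹, we have φ(βⁿ) = e_nβⁿ⁻¹ with e_n ∈ ℤ_(2). Over ℝ the sequence gives π_{4n−1}𝕊(ℝ) = ℤ_(2)/e_n. By (Q2), e_n is 8n times a unit. ∎

## 6. Proof of Theorem B

By (Q5), and by Lemma 3.1 in the henselian case, L₁ and L₂ are killed by 2, and L₂ = 0 unless R has characteristic 2. (For local rings of smooth schemes over a field, use injectivity into the function field.)

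Let T = 𝕊(R) and ℓ = kw(R). Theorem A gives a fibre sequence of T-modules T → ℓ → Σ⁴ℓ. By Proposition 3.2(d), π_mΣ⁴ℓ = 0 for m ≤ 2. So π_mT → π_mℓ is bijective for m ≤ 1 and onto for m = 2. This proves the theorem for m ≤ 1.

Write m = 4n+r with n ≥ 0 and −1 ≤ r ≤ 2. Then π_mℓ = L_rβⁿ, and every y ∈ L_r comes from π_rT. By T-linearity,

φ(y) = 0, and φ(yβⁿ) = e_n yβⁿ⁻¹ for n ≥ 1.

So the kernel of φ in degree 4n+r is L_r[8n], where L_r[0] = L_r. For n ≥ 1, the cokernel in that degree is L_r/8n. The exact sequences

$$0\to\operatorname{coker}(\pi_{m+1}\varphi)\to\pi_mT\to\ker(\pi_m\varphi)\to0\tag{4}$$

therefore have the end terms stated in the theorem. It remains to split them.

Suppose r = 2. Then either the right-hand term vanishes, or R has characteristic 2. In the latter case 2 = 0 in π₀T, so (4) is a sequence of 𝔽₂-vector spaces and splits.

Suppose r ≤ 1 and n ≥ 1. The relation φ(βⁿ) = e_nβⁿ⁻¹ gives a map of fibre sequences

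$$\begin{array}{ccccc}
\Sigma^{4n-1}T/e_n&\to&\Sigma^{4n}T&\xrightarrow{e_n}&\Sigma^{4n}T\\
\downarrow&&\downarrow{\scriptstyle\beta^n}&&\downarrow{\scriptstyle\beta^{n-1}}\\
T&\to&\ell&\xrightarrow{\varphi}&\Sigma^4\ell .
\end{array}$$

It maps the universal coefficient sequence

0 → (π_{r+1}T)/e_n → π_{r+1}(T/e_n) → (π_rT)[e_n] → 0

to (4), by an isomorphism on the right-hand terms. The universal coefficient sequence for homotopy modulo 2^k splits when k ≥ 2 [We, IV.2]. Since 8 divides e_n, the sequence (4) splits too. ∎

*Proof of Corollary D.* Substitute L₋₁, L₀, L₁, L₂ = 0, ℤ_(2), ℤ/2, 0 into Theorem B to get the 2-local groups. The real spectrum of ℤ is a point, so after inverting 2 the groups are π_m^s[1/2] by [Ba18].

For m > 0 both localizations are torsion, so the group is their direct sum. For m = 0, the unit map from ℤ is an isomorphism after both localizations. The last assertion is Theorem C, proved below. ∎

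The ring π_*𝕊(ℤ) is also determined. Let ∂: Σ³kw → 𝕊 be the boundary map of Theorem A. Put x_n = ∂(βⁿ⁻¹) ∈ π_{4n−1} for n ≥ 1, and let ξ_k generate π_{4k+1} for k ≥ 0. Since ∂ is linear over π_*𝕊(ℤ), the product x_nξ_k generates π_{4(n+k)}. The products x_nx_k and ξ_nξ_k vanish for degree reasons.

## 7. Proof of Theorem C

As in [AM] and [ORØ], the input is a vanishing line. We apply it to the cofibre C = **1**/η, and we use the stronger vanishing line available at the prime 3. Write Cη for the topological cofibre, and put

$$G^{s,t}=\operatorname{Ext}^{s,t}_{MU_*MU}(MU_*,MU_*C\eta).$$

**Lemma 7.1.** G^{s,t} = 0 for t < 6s−4.

*Proof.* The groups are finitely generated, so we work at one prime p at a time. The algebraic Novikov spectral sequence ([AM, §3], [Ra, §4.4]) starts from H^{s,t}(P; Q^j ⊗ H_*Cη). Here P is the polynomial part of the dual Steenrod algebra (the subalgebra of squares if p = 2). The comodules Q^j are concentrated in even degrees ≥ 0.

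Let p = 2. Halving degrees turns P into the dual Steenrod algebra. The coefficients become free over the exterior algebra on Sq¹, because H_*Cη does. Adams's theorem [Ad, Theorem 2.1] says that the cohomology of such a comodule vanishes in internal degrees below

12k, 12k+2, 12k+4, 12k+7 for s = 4k, 4k+1, 4k+2, 4k+3 respectively.

Each bound is at least 3s−2. Doubling gives the claim.

For p ≥ 5, the reduced cobar complex vanishes for t < 8s.

For p = 3, filter the coefficients by degree to reduce to H^{s,t}(P; 𝔽₃). The May spectral sequence [Ra, §3.2] bounds this by an algebra with one exterior generator in (s,t) = (1,4), whose other generators all have s ≤ 2 and t ≥ 12. So it vanishes for t < 6s−2. ∎

At p = 2 there is an exact sequence

$$G^{s,t+2}_{(2)}\to\operatorname{Ext}^{s,t}\xrightarrow{\ \alpha_1\ }\operatorname{Ext}^{s+1,t+2}\to G^{s+1,t+2}_{(2)} .$$

So multiplication by α₁ is injective for t < 6s−6 and onto for t < 6s. Both conditions persist under (s,t) ↦ (s+1, t+2). This proves the assertion about Ext.

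Now put c = 2 if D is ℤ or a field, and c = 3 for other Dedekind domains.

**Proposition 7.2.** π_{m+(n)}C(D) = 0 for 2n > 3m+c.

*Proof.* Fix such m and n, and let Y^• = MGL^{∧(•+1)} ∧ C. Write f_q and s_q for effective covers and slices.

*Step 1: slices.* We follow the computation of Voevodsky, Levine [Le] and [RSØ]. Over D we have s₀**1** = Hℤ [BHo, Appendix B]. By (Q3b) and Spitzweck's theorem [Sp10], s_qMGL = Σ^{q+(q)}H(MU_{2q}), and f_qMGL is q-connective.

Each Y^r is a sum of spectra Σ^{j+(j)}MGL with j ≥ 0. So Y^r is effective and f_qY^r is q-connective. Since C = Σ^{−1−(1)}ℙ², its MGL-coaction is given by the same formal group law formulas as in topology. Hence

$$s_qY^\bullet\simeq\Sigma^{q+(q)}H\big(\pi_{2q}(MU^{\wedge(\bullet+1)}\wedge C\eta)\big).$$

This identification is coherent because the endomorphism spectrum of Hℤ as an Hℤ-module is discrete. The normalized cobar complex in internal degree 2q is a bounded complex of finitely generated free abelian groups. Therefore

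$$\operatorname{Tot}s_qY^\bullet\simeq\bigoplus_s\Sigma^{q-s+(q)}H(G^{s,2q}).$$

*Step 2: π_{m+(n)} Tot s_qY^• vanishes for every q.* The summand indexed by s contributes the motivic cohomology group H^{a,b}(D; G^{s,2q}), where b = q−n and a−b = q−s−m. If G^{s,2q} ≠ 0, Lemma 7.1 gives

2q ≤ 3(q−s) + 2.

By [Sp18], the group H^{a,b} can be nonzero only in two cases.

* b ≥ 0 and a ≤ b. Then q ≥ n and q−s ≤ m, so 2n ≤ 3m+2.
* b ≥ 1 and a = b+1. Then q ≥ n+1 and q−s = m+1, so 2n ≤ 3m+3.

The second case does not occur for fields, or for ℤ [Rö, Lemma 4.3]. So 2n > 3m+c excludes all contributions.

*Step 3: every class has infinite MGL-Adams filtration.* Fix N. The spectrum Tot_N f_qY^• is (q−N)-connective. By (t3), for large q the map

π_{m+(n)} Tot_N Y^• → π_{m+(n)} Tot_N(Y^•/f_qY^•)

is injective. The map from C to Tot_N(Y^•/f_qY^•) factors through Tot(Y^•/f_qY^•). This is a finite extension of the spectra in Step 2, so its π_{m+(n)} vanishes.

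Thus π_{m+(n)}C → π_{m+(n)} Tot_N Y^• is zero. With J = fib(**1** → MGL), this says that every class in π_{m+(n)}C lifts to J^{∧(N+1)} ∧ C, for every N.

*Step 4: convergence.* The standard map C → MGL has 2-connective cofibre, by the Thom cell filtration of the Grassmannians (see [Ho, §3]). Hence η factors as 𝔾_m → J → **1**, where the first map has 1-connective cofibre.

The element η² acts as zero on C = **1**/η. So it acts as zero on each layer M_k = C_{≥k}/C_{≥k+1} of the t-structure. Consider the composite

J^{∧2} ∧ C_{≥k} → C_{≥k} → M_k.

Its restriction to 𝔾_m^{∧2} ∧ C_{≥k} factors through η² on M_k, so is null. The cofibre of 𝔾_m^{∧2} ∧ C_{≥k} → J^{∧2} ∧ C_{≥k} is (k+1)-connective, and so has no nonzero maps to M_k. Hence the composite is null, and J^{∧2} ∧ C_{≥k} → C_{≥k} lifts to C_{≥k+1}.

Since C is connective, induction shows that J^{∧2k} ∧ C → C factors through C_{≥k}. For k ≥ m+2 we have π_{m+(n)}C_{≥k}(D) = 0 by (t3). With Step 3, this proves the proposition. ∎

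Finally, consider the exact sequence

$$\pi_{m+1+(n+1)}C\to\pi_{m+(n)}\mathbf 1\xrightarrow{\ \eta\ }\pi_{m+(n+1)}\mathbf 1\to\pi_{m+(n+1)}C .$$

By Proposition 7.2, multiplication by η is onto for 2n > 3m+c−2 and injective for 2n > 3m+c+1. Both conditions persist as n increases. Passing to the colimit proves Theorem C. ∎
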